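\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{center}{\bf\Large Degenerate resonance for the forced pendulum equation}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

We consider the periodic problem
\begin{equation}\label{pend}
u''+cu'+a\sin u=h(t)+s,\qquad u(t+T)=u(t),
\end{equation}
where $a,T>0$, $c\in\R$, $h$ is a continuous $T$-periodic function with mean zero, and $s$ is a real parameter. The operator $u''+cu'$ has principal eigenvalue zero, with constant eigenfunctions. Thus \eqref{pend} is at resonance, and $s$ is the component of the forcing along the eigenfunction.

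Let us begin with what is known. If $a=0$, the problem is solvable only for $s=0$. A bounded nonlinearity with different limits at $\pm\infty$ enlarges this single value to an interval with interior, as in the theorem of Landesman and Lazer \cite{LL}. The sine has no such limits. Still, the values of $s$ for which \eqref{pend} is solvable form a nonempty compact interval
$$[s^*_-(h),s^*_+(h)],$$
which contains zero when $c=0$; see \cite{Ha}, \cite{Ca}, \cite{Da}, \cite{MW}, \cite{FM}.

Can this interval reduce to a point? This question, known as the {\it degeneracy problem}, dates from the 1980s and is discussed in Mawhin's survey \cite{M}. To our knowledge it has remained open, both with and without friction. For $c=0$, Mawhin and Willem \cite{MW} proved that the interval has interior for an open and dense set of $h$. Further genericity and prevalence results are in \cite{MMOW} and \cite{O}. Kannan and Ortega \cite{KO} showed that the interval can be arbitrarily short. Ortega and Tarallo \cite{OT} characterized degeneracy by the existence of an unbounded path of periodic solutions. Degenerate equations are known in wider classes of pendulum type (see Section \ref{disc}), but not of the form \eqref{pend}.

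We prove that degeneracy occurs for all values of the parameters.

\begin{teo}\label{teo1}
For every $a>0$, $c\in\R$ and $T>0$ there is a real-analytic $T$-periodic function $h$ with mean zero such that $s^*_-(h)=s^*_+(h)$.
\end{teo}

Call the common value $s^*$; it is zero if $c=0$. The next theorem describes the solutions.

\begin{teo}\label{teo2}
The function $h$ in Theorem \ref{teo1} can be chosen with the following properties.
\begin{enumerate}
\item For $s=s^*$ the solutions of \eqref{pend} form a continuous curve $\{u_\xi\}_{\xi\in\R}$, where $u_\xi$ has mean $\xi$ and $u_{\xi+2\pi}=u_\xi+2\pi$.
\item For $s\ne s^*$ every solution of the differential equation in \eqref{pend} is unbounded on $[0,\infty)$.
\end{enumerate}
\end{teo}

The values $s^*_\pm(h)$ have an analogue in the treatment of resonance for Hamilton-Jacobi-Bellman operators by Felmer, Quaas and Sirakov \cite{FQS}. In place of the Fredholm alternative they use the critical coefficient of the principal eigenfunction, regarded as a function of the forcing. They evaluate it on the limit problems which appear far out along the eigenfunctions. We consider a limit problem along {\it imaginary} multiples of the eigenfunction, where the sine reduces to one exponential.

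In this limit problem the coefficient $s$ vanishes identically for certain forcings built from Blaschke products. These are not admissible, because their second primitive is not periodic. We make it periodic by a change which has little effect on $s$. We then have to cancel that effect exactly, which imposes infinitely many conditions. This is possible because the complex solutions have singular points, which we call poles, and to leading order $s$ responds to the values of the forcing at these points.

Several tools come from elsewhere. The reduction to a scalar function $s(\xi)$ is classical \cite{Ca}. The use of coefficients with only positive frequencies is familiar from the linear theory of Gasymov \cite{Ga}. The analysis of the pendulum near its complex singularities is standard in the theory of separatrix splitting \cite{Ge}. Iteration on shrinking complex domains comes from KAM theory \cite{Mo}. For a related construction of invariant curves of periodic points, in billiards, see \cite{KZ}.

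Section \ref{prel} reduces the theorems to the construction of a curve of solutions. Section \ref{base} treats the limit problem. In Section \ref{bounds} we set up an iteration and obtain bounds near the poles, and in Section \ref{corr} we construct one correction. The theorems are proved in Section \ref{proofs}, and Section \ref{disc} contains comments and examples.

\section{Preliminaries and variation of $s$}\label{prel}

\begin{lemma}\label{touch}
Suppose that for $s=s^*$ problem \eqref{pend} has solutions $u_\xi$, $\xi\in\R$, continuous in $\xi$ in the uniform norm, with $u_{\xi+2\pi}=u_\xi+2\pi$. Then it has no other solutions for $s=s^*$. For $s\neq s^*$ the differential equation has no solution bounded on $[0,\infty)$.
\end{lemma}
\pf Let $u$ be a solution bounded on $[0,\infty)$, with $s\ge s^*$. By the equation and interpolation, $u'$ and $u''$ are bounded there too. The function $\xi\mapsto\limsup_{t\to\infty}(u-u_\xi)(t)$ is continuous and decreases by $2\pi$ when $\xi$ increases by $2\pi$, so it has a zero $\xi$. A limit of translates of $u$ by multiples of $T$ is then a solution $\bar u\le u_\xi$ on $\R$ which touches $u_\xi$. At the contact point $0\le(u_\xi-\bar u)''=s^*-s$. Hence $s=s^*$, and $\bar u=u_\xi$ by uniqueness for the Cauchy problem. If $u$ is $T$-periodic, then $u=\bar u$. For $s<s^*$ use the lower limit. \epf

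Until the end of Section \ref{proofs} we write $T=2L$, $a=4\ep$, and assume $\ep,|c|\le1$. Let $P$ be $2L$-periodic. The substitutions
$$h=P''+cP',\qquad u=\xi+P-iz,\qquad \zeta=\ep e^{i\xi}$$
turn the equation into
\begin{equation}\label{z}
z''+cz'=-2\zeta e^{iP+z}+2\ep^2\zeta^{-1}e^{-iP-z}+is.
\end{equation}
We allow $t,\zeta,s$ to be complex, and always write
$$x=\re t,\qquad \zeta=e^{-i\lambda}.$$
Real $\xi$ corresponds to $\im\lambda=\log\ep$. The function $y=z+iP+\log(-2\zeta)$ satisfies
\begin{equation}\label{y}
y''+cy'=e^y+q,\qquad q=i(P''+cP'+s)-4\ep^2e^{-y}.
\end{equation}
We couple \eqref{z} with its adjoint linearization, in which $\nu$ is an unknown constant:
\begin{equation}\label{phi}
\phi''-c\phi'=W\phi+\nu,\qquad W=e^y+4\ep^2e^{-y}.
\end{equation}

Let $\Gamma$ be a path from $-L$ to $L$ near which $P$ is holomorphic. By {\it the problem on $\Gamma$} we mean \eqref{z}, \eqref{phi} along $\Gamma$, with the conditions
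\begin{equation}\label{bc}
(z,z',\phi,\phi')(L)=(z,z',\phi,\phi')(-L),\qquad \int_\Gamma z\,dt=0,\qquad \int_\Gamma\phi\,dt=2L.
\end{equation}
Let $X\in\mathbb C^6$ consist of $s$, $\nu$ and the Cauchy data at $-L$. Then \eqref{bc} is a holomorphic system $\Psi(X)=0$. We denote its Jacobian matrix at a solution by $J$. By Cauchy's theorem, neither \eqref{bc} nor $J$ changes when $\Gamma$ is deformed within a set near which $P$ and the solution are holomorphic.

\begin{lemma}\label{var}
Let $Q$ be $2L$-periodic and holomorphic near $\Gamma$, with $\int_\Gamma Q\,dt=0$. Suppose the problem on $\Gamma$ for $P+\theta Q$ has solutions depending holomorphically on $\theta$. Then at $\theta=0$
$$2L\,\partial_\theta s=-\int_\Gamma\phi\,(Q''+cQ')\,dt.$$
\end{lemma}
\pf The function $v=\partial_\theta y$ satisfies the periodic boundary conditions, has integral zero, and solves $v''+cv'-Wv=i(Q''+cQ'+\partial_\theta s)$. Multiply by $\phi$ and integrate by parts. The left side becomes $\nu\int_\Gamma v\,dt=0$. \epf

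If $S(\lambda)=\sum_{j\in\Z}S_je^{-ij\lambda}$ is holomorphic in a horizontal strip, we put
$$S^+(\lambda)=\sum_{j\ge1}S_je^{-ij\lambda},\qquad \|S\|_\sigma^2=\int_{-\pi}^{\pi}|S(x+i\sigma)|^2dx.$$
Note that $\|S^+\|_\sigma\le\|S\|_\sigma$, and that $\|S^+\|_\sigma$ is nondecreasing in $\sigma$.

\medskip
\noindent{\bf Constants.} We choose, in this order, a small $\delta_0$, a large integer $n$ (which determines $L$), a small $\eta\le\delta_0^3$, and finally small $\ep$, $|c|$ and $1-r$, where $r$ is introduced below. The letter $C$ denotes absolute constants. The letter $D$ denotes constants which depend only on $\delta_0$ and $n$. We set
$$\delta_m=2^{-m}\delta_0,\quad \kappa=\delta_0^{1/12},\quad \sigma_m=3+12\delta_m,\quad \Sigma_m=\{\log\ep\le\im\lambda\le\sigma_m\}.$$

\section{Resonance at imaginary infinity}\label{base}

Let $L=20\pi n/19$, and for $0\le r<1$ put
$$\beta_r(t)=\frac{e^{i\pi t/L}+r}{1+re^{i\pi t/L}},\qquad w=(\beta_0\,\beta_{9/10})^n=e^{iP_*},\qquad P_*(0)=0.$$
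Then $P_*$ is real on $\R$ and $P_*(t+2L)=P_*(t)+4\pi n$. A computation gives $P_*'(0)=1$ and $P_*'(\pm L)=19$. As $n\to\infty$, locally uniformly in $\mathbb C$,
\begin{equation}\label{lim}
P_*(t)\to t,\qquad w(\pm L+t)\to e^{19it}.
\end{equation}
In the upper half-plane $w$ is holomorphic and $|w|\le|\beta_0|^n\le e^{-\im t/2}$.

For $\ep=c=s=\nu=0$ and $P(t)=t$, equations \eqref{z} and \eqref{phi} have the solution $z_\infty(t-\lambda)$, $\phi_\infty(t-\lambda)$, where
$$z_\infty(t)=-2\log(1-e^{it}),\qquad \phi_\infty(t)=\frac{1+e^{it}}{1-e^{it}}=i\cot\frac t2 .$$
Its poles are the points of $\lambda+2\pi\Z$, and the residues of $\phi_\infty$ are $2i$.

Let $F_0$ be the continuous function on $[-L,L]$ which equals $20$ for $|x|\le L-2$, vanishes for $|x|\ge L-1$, and is affine in between. Put
$$\Gamma_0=\{x+iF_0(x):|x|\le L\},\qquad V_0=\{|x|\le L,\ 0\le\im t\le F_0(x)\}.$$
To stay above a pole $p$ we use the profile
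$$b(x;p,\delta)=\im p+\max\bigl\{\delta-|x-\re p|,\ -(\tfrac12+\sqrt\delta)|x-\re p|\bigr\}.$$
Let $f_0^\lambda(x)=\max\{1,\max_{\mu\in\lambda+2\pi\Z}b(x;\mu,\delta_0)\}$ and
$$R_0(\lambda)=\Gamma_0\cup\{|x|\le30,\ f_0^\lambda(x)\le\im t\le F_0(x)\}.$$
We call the rectangle $\{|x|\le30,\ 0\le\im t\le20\}$ the {\it window}.

\begin{prop}\label{exact}
Let $n$ be large, $\ep=c=0$, $P=P_*$ and $\im\lambda\le\sigma_0$. The problem on $\Gamma_0$ has a solution $(Z,\Phi)$, with $s=\nu=0$, such that the following hold.
\begin{enumerate}
\item $Z$ and $\Phi$ are holomorphic near $R_0(\lambda)$ and above $\Gamma_0$. They are $2L$-periodic above $\Gamma_0$, and tend to $0$ and $1$ as $\im t\to\infty$.
\item On the part of $R_0(\lambda)$ in the window they are within $\delta_0^3$ of $z_\infty(t-\lambda)$ and $\phi_\infty(t-\lambda)$, together with their first derivatives.
\item $Z,Z',\Phi,\Phi'$ on $R_0(\lambda)$, and the matrix $J^{-1}$, are bounded by $D$. The solution is holomorphic in $\zeta$, and $|Z|+|Z'|\le D|\zeta|$ on $\Gamma_0$.
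\end{enumerate}
\end{prop}
\pf For $|\zeta|\le e^4$ and $\im t\ge19$ consider
$$Z(t)=2\zeta\int_0^\infty\sigma\,w(t+i\sigma)\,e^{Z(t+i\sigma)}\,d\sigma .$$
On the set of holomorphic functions with $|Z|\le1$, both the size and the Lipschitz constant of the right side are at most $8e^5e^{-\im t/2}<1/2$. So there is a unique solution in this set. It is holomorphic in $(t,\zeta)$, $2L$-periodic, vanishes for $\zeta=0$, decays as $\im t\to\infty$, and satisfies $Z''=-2\zeta we^Z$. The function $\Phi=1+\zeta\partial_\zeta Z$ solves \eqref{phi}.

By \eqref{lim}, Montel's theorem and uniqueness for the limiting integral equations,
$$Z(t)\to-2\log(1-\zeta e^{it}),\qquad Z(\pm L+t)\to-2\log(1-\zeta e^{19it}/361)$$
locally uniformly in $\im t>19$, as $n\to\infty$. The second limit is regular for $\im t\ge0$, since $e^4<361$. The first is regular on the part of $R_0(\lambda)$ in the window, which stays at distance at least $\delta_0/2$ from its poles. Continuous dependence along vertical segments gives 1, 2 and the bounds on the functions. Moving $\Gamma_0$ to $i\infty$ gives the integral conditions in \eqref{bc}.

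The matrix $J$ is block triangular. Both diagonal blocks correspond to the linear problem
$$v''-Wv=\alpha,\qquad v\text{ periodic},\qquad \int_{\Gamma_0}v\,dt=0,$$
with unknown constant $\alpha$. Multiplying by $\Phi$ and integrating gives $\alpha=0$. Then $v$ continues periodically above $\Gamma_0$, and $(v/\Phi)'=\alpha_1\Phi^{-2}$ for large $\im t$, with $\alpha_1$ constant. Integration over a period gives $\alpha_1=0$, because $\Phi\to1$. So $v$ is a multiple of $\Phi$ with integral zero, that is, $v=0$. Thus $J$ is invertible on the compact disc $|\zeta|\le e^{\sigma_0}$. \epf

We fix $n$, so large that also $P_*(t)-t$ has $C^2$ norm at most $\delta_0^3$ in the window. Next we remove the winding of $P_*$. Define $P_0$ by
$$e^{iP_0}=w\,\beta_r^{-2n},\qquad P_0(0)=0.$$
This function is real-analytic, real and $2L$-periodic on $\R$, and holomorphic near $V_0$. As $r\to1$ we have $\beta_r\to1$ locally uniformly in $|x|<L$. Since $V_0$ consists of real points when $|x|\ge L-1$, we have $|e^{\pm iP_0}|\le D$ on $V_0$.

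\begin{prop}\label{start}
If $\ep>0$, $|c|$ and $1-r$ are small enough, then for $P=P_0$ and $\lambda\in\Sigma_0$ the problem on $\Gamma_0$ has a solution which is holomorphic near $R_0(\lambda)$, and holomorphic and $2\pi$-periodic in $\lambda$. The quantities $s,\nu,J$, and the functions $z,z',\phi,\phi'$ on $R_0(\lambda)$, are within $\eta$ of those in Proposition \ref{exact}. Moreover $\|2Ls\|_{\sigma_0}\le\eta^2$, and $P_0-P_*$ has $C^2$ norm at most $\eta$ in the window.
\end{prop}
\pf On $\Sigma_0$ we have $|\ep^2/\zeta|\le\ep$. Also $e^{iP_0}\to w$ in $L^1(\Gamma_0)$ and uniformly in the window. By Gronwall's inequality, the solutions of the Cauchy problems, and hence the maps $\Psi$, converge to those for Proposition \ref{exact}. The convergence is uniform in $\lambda\in\Sigma_0$ and in $X$ in a ball of fixed radius about the unperturbed zero. Cauchy's estimates give convergence of the derivatives in $X$, and the implicit function theorem applies. \epf

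\section{A priori bounds near the poles}\label{bounds}

We shall construct functions $P_m$, together with:
\begin{itemize}
\item Lipschitz functions $F_m$, which define $\Gamma_m$ and $V_m$ as above;
\item solutions $z_m,\phi_m,s_m,\nu_m$ of the problem on $\Gamma_m$ for $P_m$, with Jacobian $J_m$;
\item approximate poles $\tau_m(\mu)$ and residues $A_m(\mu)$, holomorphic on
$$\Pi_m=\{|\re\mu|\le7,\ 2\le\im\mu\le\sigma_m\}.$$
\end{itemize}
Stage zero is Proposition \ref{start}, with $\tau_0(\mu)=\mu$ and $A_0=2i$.

For $\mu\in\Pi_m$ let $b_m^\mu=\min_{j\le m}b(\cdot\,;\tau_j(\mu),\delta_j)$. For all other $\mu$ with $\im\mu\le\sigma_m$ let $\tau_m(\mu)=\mu$ and $b_m^\mu=b(\cdot\,;\mu,\delta_0)$. Put
\begin{gather*}
f_m^\lambda=\max\Bigl\{1,\max_{\mu\in\lambda+2\pi\Z}b_m^\mu\Bigr\},\qquad
\Delta_m(\mu)=\{b_m^\mu(x)\le\im t<b_{m-1}^\mu(x)\},\\
R_m(\lambda)=\Gamma_m\cup\{|x|\le30,\ f_m^\lambda(x)\le\im t\le F_m(x)\}.
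\end{gather*}
Thus $\Delta_m(\mu)$ is the piece added near a pole at stage $m\ge1$.

Near a pole we replace $y,y',\phi,\phi'$ by the slowly varying quantities
$$N=t-d,\qquad E=\tfrac12y'^2-e^y,\qquad A=\frac{2d\phi-d^2\phi'}3,\qquad B=\frac{\phi+d\phi'}{3d^2},$$
where $d=-2/y'$. The inverse relations are
\begin{equation}\label{inv}
d=t-N,\qquad e^y=\frac2{d^2}-E,\qquad \phi=\frac Ad+Bd^2,\qquad \phi'=-\frac A{d^2}+2Bd.
\end{equation}

We require the following at stage $m$. When $m=0$, comparisons with stage $m-1$ and references to $\Delta_m$ are omitted.
\begin{itemize}
\item[(H1)] $F_m\le F_{m-1}$, $F_m=F_0$ for $|x|\ge25$, and $f_m^\lambda\le F_m$ on $[-30,30]$ for $\lambda\in\Sigma_m$. The function $P_m-P_{m-1}$ is real on $\R$, $2L$-periodic, and holomorphic near $V_m\cup\{|\im t|\le2\}$. On this set it and its first two derivatives are bounded by $\eta\delta_{m-1}^3$.
\item[(H2)] $|\tau_m-\tau_{m-1}|\le2\delta_{m-1}^{7/4}$ and $|A_m-A_{m-1}|\le2\delta_{m-1}^{3/4}$ on $\Pi_m$.
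\item[(H3)] The solution is holomorphic and $2\pi$-periodic in $\lambda\in\Sigma_m$, and holomorphic in $t$ near $R_m(\lambda)$. The quantities $s,\nu,J$, and the functions $z,z',\phi,\phi'$ on $R_m(\lambda)\cap R_{m-1}(\lambda)$, are within $\eta\delta_{m-1}^3$ of those at stage $m-1$.
\item[(H4)] For $\lambda=\mu\in\Pi_m$, at the point $\tau_m(\mu)+i\delta_m$ and on $\Delta_m(\mu)$,
$$|N-\tau_m|\le\delta_m^{7/4},\quad |E|\le\delta_m^{-9/8},\quad |A-A_m|\le\delta_m^{3/4},\quad |B|\le\delta_m^{-9/4}.$$
\item[(H5)] $\|2Ls_m^+\|_{\sigma_m}\le\eta^22^{-\ell m}$, where $\ell$ is an absolute constant fixed in Section \ref{proofs}.
\end{itemize}

We shall use the following consequence of the definitions. Suppose the bounds in (H4) hold at $\tau_m+i\delta_m$, and $y,y',\phi,\phi'$ are changed there by $O(\delta_m^3)$. Then
\begin{equation}\label{change}
N,A\text{ change by }O(\delta_m^4),\qquad E,B\text{ change by }O(\delta_m).
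\end{equation}
For the explicit solution we have $d=2\tan\frac{t-\lambda}2$, $E=-\frac12$, $A=2i+\frac i6d^2$ and $B=-\frac i{6d}$. So Propositions \ref{exact} and \ref{start}, with \eqref{change}, show that (H1)--(H5) hold for $m=0$. From now on we assume that they hold up to stage $m$.

\begin{lemma}\label{geom}
Let $\Pi_m'=\{|\re\mu|\le6,\ \frac52\le\im\mu\le\sigma_m-\delta_m\}$. Then
\begin{equation}\label{hold}
\|\tau_m'-1\|_{C^{2/3}(\Pi_m')}+\|A_m-2i\|_{C^{2/3}(\Pi_m')}\le C\kappa.
\end{equation}
For $\mu\in\Pi_m$ and $x'=x-\re\tau_m(\mu)$,
\begin{equation}\label{cone}
\delta_m-|x'|\le b_m^\mu(x)-\im\tau_m(\mu)\le\delta_m-\tfrac12|x'|.
\end{equation}
If $m\ge1$, then $\Delta_m(\mu)$ contains $\tau_m(\mu)+i\delta_m$, and on it $|x'|\le8\delta_m$ and $\delta_m/2\le|t-\tau_m(\mu)|\le C\delta_m$.
\end{lemma}
\pf Only (H2) is used. For $j\le m$, $\Pi_j$ contains the $\delta_j$-neighborhood of $\Pi_m'$. By Cauchy's estimates, $\tau_j'-\tau_{j-1}'$ and $A_j-A_{j-1}$ are $O(\delta_j^{3/4})$ on $\Pi'_m$, with derivatives $O(\delta_j^{-1/4})$. Their $C^{2/3}$ norms are therefore $O(\delta_j^{1/12})$, and \eqref{hold} follows by summation.

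The upper bound in \eqref{cone} is immediate. The lower bound follows from $|\tau_j-\tau_m|\le C\delta_j^{7/4}$. The same estimate shows that the profiles with $j<m$ pass strictly above $\tau_m+i\delta_m$. For $|x'|\ge8\delta_m$, the profiles with $j=m$ and $j=m-1$ are both given by the second term in their definition. There the former exceeds the latter by at least
$$(\sqrt{\delta_{m-1}}-\sqrt{\delta_m})\,|x'|-2|\tau_m-\tau_{m-1}|>0.$$
So $|x'|\le8\delta_m$ on $\Delta_m(\mu)$, and the rest follows from \eqref{cone} for $m$ and $m-1$. \epf

Given $\lambda\in\Sigma_m$, let $\Lambda=(\lambda+2\pi\Z)\cap\Pi_m$. This set has at most three elements. Put $\rho(t)=\min\{1,\dist(t,\tau_m(\Lambda))\}$ and
$$M(t)=\phi_\infty(t-\lambda)+\sum_{\mu\in\Lambda}\Bigl(\frac{A_m(\mu)}{t-\tau_m(\mu)}-\frac{2i}{t-\mu}\Bigr).$$

\begin{lemma}\label{apriori}
On $R_m(\lambda)$ we have $\rho\ge\delta_m/2$ and
$$|e^{y_m}|+4\ep^2|e^{-y_m}|\le D+C\rho^{-2},\qquad |\phi_m|\le D\rho^{-1}.$$
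On its part in the window, $|\phi_m-M|\le C\kappa\rho^{-1/3}$.
\end{lemma}
\pf The bound on $\rho$ follows from \eqref{cone}. A point $t\in R_m(\lambda)$ either lies in all of $R_0,\dots,R_m$, or lies in some $\Delta_j(\mu)$, $\mu\in\Lambda$, and in $R_j,\dots,R_m$.

In the first case $\rho\ge\delta_0/4$, and Section \ref{base}, (H1) and (H3) bound all the functions by $D$. In the window they give $|\phi_m-\phi_\infty(t-\lambda)|\le C\delta_0^3$, while (H2) gives
$$|M-\phi_\infty(t-\lambda)|\le C\delta_0^{3/4}\rho^{-1}\le C\kappa\rho^{-1/3}.$$

In the second case $\rho$ is comparable to $\delta_j$. Use (H4) at stage $j$ and \eqref{inv}, and sum the later changes by (H1)--(H3). We find that $|e^{y_m}|$ is comparable to $\rho^{-2}$, and
$$\Bigl|\phi_m-\frac{A_m(\mu)}{t-\tau_m(\mu)}\Bigr|\le C\rho^{-1/4}.$$
The remaining part of $M$ is bounded by $C$ there. Finally $\rho^{-1/4}\le C\kappa\rho^{-1/3}$, since $\rho\le C\delta_0$. \epf

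The next lemma takes a solution one scale closer to a pole.

\begin{lemma}\label{refine}
Let $\lambda=\mu\in\Pi_{m+1}$ and $t_1=\tau_m(\mu)+i\delta_m$. Let $P$ be holomorphic near $\{|x|\le30,\ 0\le\im t\le f_m^\lambda(x)\}$, with $|P'|,|P''|\le2$ there. Consider a solution of \eqref{z}, \eqref{phi} along the graph of $f_m^\lambda$, with $|s|,|\nu|\le1$. Suppose $y,y',\phi,\phi'$ at $t_1$ are within $2\delta_m^3$ of their values at stage $m$. Define
$$\tau_{m+1}(\mu)=N(t_1),\qquad A_{m+1}(\mu)=A(t_1).$$
Then the solution continues to $\Delta_{m+1}(\mu)$, and the inequalities in (H2) and (H4) hold at $\mu$ for stage $m+1$.
\end{lemma}
\pf Write $\delta=\delta_m$. The inequalities in (H2) follow from (H4) and \eqref{change}, so the geometric statements of Lemma \ref{geom} hold at $\mu$ for $m+1$. We reach each point of $\Delta_{m+1}(\mu)$ from $t_1$ by following the graph of $f_m^\lambda$ and then going down vertically. These paths have length at most $C\delta$, and $\delta/4\le|t-\tau_{m+1}|\le C\delta$ on them.

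Put $\psi=\phi''-2\phi/d^2=c\phi'+(4\ep^2e^{-y}-E)\phi+\nu$. From \eqref{y} and \eqref{phi},
\begin{align*}
N'&=\tfrac12(E-q)d^2-cd, & 3A'&=-d^2\psi-2N'(\phi-d\phi'),\\
E'&=-2q/d-4c/d^2, & 3B'&=\psi/d+N'(2\phi/d^3+\phi'/d^2).
\end{align*}
Suppose that along an initial part of one of the paths
$$|N-\tau_{m+1}|\le\delta/8,\quad |E|\le2\delta^{-9/8},\quad |A|\le3,\quad |B|\le2\delta^{-9/4}.$$
There $|d|$ is comparable to $\delta$. By \eqref{inv}, $q=O(1)$, $\phi=O(\delta^{-1})$, $\phi'=O(\delta^{-2})$ and $\psi=O(\delta^{-17/8})$. So the variations of $N,E,A,B$ are at most
$$C\delta^{15/8},\qquad C\delta^{-1},\qquad C\delta^{7/8},\qquad C\delta^{-17/8},$$
respectively. For small $\delta_0$ this improves all four assumed bounds, which therefore hold along the whole path. It also gives (H4) with $\delta_{m+1}=\delta/2$. The paths depend continuously on their endpoints, so the continuation is single-valued. \epf

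\section{A correction of the forcing}\label{corr}

Let $g=2Ls_m^+$ and $\|g\|=\|g\|_{\sigma_m}$. Let $I$ be the segment $[-\pi,\pi]+i(\sigma_m-\delta_m)$, and let $\gamma=\tau_m(I)$. With $K(t)=\frac\pi{2L}\cot\frac{\pi t}{2L}$ we define
$$k_0(t)=\frac1{4\pi^2}\int_I\frac{g(\omega)\,\tau_m'(\omega)}{A_m(\omega)}\,K(t-\tau_m(\omega))\,d\omega,\qquad k(t)=k_0(t)+\overline{k_0(\bar t)}-k_1.$$
The real constant $k_1$ is chosen so that $k$ has mean zero on $\R$. The function $k$ is real on $\R$, $2L$-periodic, and holomorphic off the translates of $\gamma$ and of its conjugate. It has a finite limit as $\im t\to\infty$. By \eqref{hold} and the Cauchy-Schwarz inequality,
\begin{equation}\label{kb}
|k(t)|\le C\|g\|\bigl(1+\dist(t,\gamma)^{-1/2}\bigr),\qquad t\in V_0\setminus\gamma.
\end{equation}
We lower the path below $\gamma$ by setting
$$F_{m+1}(x)=\min\Bigl\{F_m(x),\ \min_{p\in\gamma}\bigl(\im p-\delta_m+|x-\re p|\bigr)\Bigr\}.$$
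Then $F_{m+1}=F_0$ for $|x|\ge25$, and $\dist(V_{m+1},\gamma)\ge\delta_m/2$. Let $Q$ be the periodic solution with mean zero of $Q''+cQ'=k$. It is real on $\R$, and continues holomorphically along vertical segments, with
\begin{equation}\label{Qb}
|Q|+|Q'|+|Q''|\le D2^m\|g\|\quad\text{on }V_{m+1}\cup\{|\im t|\le2\}.
\end{equation}

\begin{lemma}\label{gap}
Let $\lambda\in\Sigma_{m+1}$. Then $f_m^\lambda\le F_{m+1}$ on $[-30,30]$. For $\mu\in\lambda+2\pi\Z$,
$$\dist\bigl(x+ib_m^\mu(x),\gamma\bigr)\ge\tfrac18|x-\re\tau_m(\mu)|.$$
\end{lemma}
\pf Let $\tau=\tau_m(\mu)$ and $p=\tau_m(\omega)$, $\omega\in I$. Note that $\im(\omega-\mu)\ge5\delta_m$. Put $\delta=\delta_m$ if $\mu\in\Pi_m'$, and $\delta=\delta_0$ otherwise. We have
$$\im(p-\tau)+\tfrac14|\re(p-\tau)|\ge2\delta.$$
Indeed, in the first case $p-\tau=(\omega-\mu)(1+O(\kappa))$ by \eqref{hold}. In the second case $p-\tau=\omega-\mu+O(\delta_0)$, and either $\im(\omega-\mu)\ge\frac12$ or $|\re(\omega-\mu)|\ge2$. Since $b_m^\mu(x)\le\im\tau+\delta-\frac12|x-\re\tau|$, it follows that
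$$b_m^\mu(x)\le\im p-\delta+\tfrac14|x-\re p|-\tfrac14|x-\re\tau|.$$
Together with (H1), this gives both assertions. \epf

In particular, for $\lambda\in\Sigma_{m+1}$ the solution at stage $m$ also solves the problem on $\Gamma_{m+1}$. The next proposition is the main estimate. In view of Lemma \ref{var}, it says that $Q$ nearly cancels $g$. The constants do not depend on $m$.

\begin{prop}\label{main}
There is a number $k_2$, independent of $\lambda$, such that for $\im\lambda=\sigma_{m+1}$
$$\Bigl|\int_{\Gamma_{m+1}}\phi_mk\,dt-g(\lambda)-k_2\Bigr|\le(C\kappa+D\eta)\|g\|.$$
\end{prop}
\pf Split $\Gamma_0$ into the top side $\Gamma_{\rm top}$ of the window and the rest, $\Gamma_{\rm out}$. Let $\Gamma_{\rm in}$ go down from $-30+20i$ to the graph of $f_m^\lambda$, follow this graph, and go up to $30+20i$. By Lemma \ref{gap} we can replace $\Gamma_{m+1}$ by $\Gamma_{\rm out}\cup\Gamma_{\rm in}$. The integral then equals
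\begin{multline*}
\int_{\Gamma_0}\Phi k+\int_{\Gamma_{\rm out}}(\phi_m-\Phi)k+\int_{\Gamma_{\rm top}}(M-\Phi)k\\
+\int_{\Gamma_{\rm in}}(\phi_m-M)k+\int_{\Gamma_{\rm in}-\Gamma_{\rm top}}Mk .
\end{multline*}

In the first term we move $\Gamma_0$ to $i\infty$. It equals $k_2=2L\lim_{\im t\to\infty}k(t)$. The second term is bounded by $D\eta\|g\|$, by Proposition \ref{start} and (H3). The third is bounded by $C\kappa\|g\|$, by Proposition \ref{exact} and (H2). By Lemmas \ref{apriori} and \ref{gap} and by \eqref{kb}, the fourth is bounded by
$$C\kappa\|g\|\Bigl(1+\int_{-30}^{30}\max_{\mu\in\lambda+2\pi\Z}|x-\re\tau_m(\mu)|^{-5/6}dx\Bigr)\le C\kappa\|g\|.$$

The loop $\Gamma_{\rm in}-\Gamma_{\rm top}$ goes once counterclockwise around $\gamma$, and $M$ is holomorphic inside it. By Fubini's theorem and Cauchy's formula, the last term is
\begin{equation}\label{last}
\frac1{4\pi}\int_Ig(\omega)\,\frac{2i\,\tau_m'(\omega)}{A_m(\omega)}\,M(\tau_m(\omega))\,d\omega .
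\end{equation}
For $\mu\in\Lambda\cap\Pi_m'$, estimate \eqref{hold} gives
$$\frac{A_m(\mu)}{A_m(\omega)}\,\frac{\tau_m'(\omega)}{\tau_m(\omega)-\tau_m(\mu)}=\frac1{\omega-\mu}+O\bigl(\kappa|\omega-\mu|^{-1/3}\bigr).$$
The same holds for the other $\mu\in\Lambda$, by (H2) and \eqref{hold}, since then $2\le|\omega-\mu|\le C$. The function $\phi_\infty(t-\lambda)-\sum_{\mu\in\Lambda}2i/(t-\mu)$ is holomorphic and bounded by $C$ within distance one of $I$. Therefore
$$\frac{2i\,\tau_m'(\omega)}{A_m(\omega)}M(\tau_m(\omega))=\phi_\infty(\omega-\lambda)+O\Bigl(\kappa+\kappa\sum_{\mu\in\Lambda}|\omega-\mu|^{-1/3}\Bigr).$$
The error has norm at most $C\kappa$ in $L^2(I)$. Finally $\phi_\infty(\omega-\lambda)=1+2\sum_{j\ge1}e^{ij(\omega-\lambda)}$ on $I$, so $\int_Ig(\omega)\phi_\infty(\omega-\lambda)\,d\omega=4\pi g(\lambda)$. Hence \eqref{last} equals $g(\lambda)+O(\kappa\|g\|)$. \epf

For the nonlinear terms a rough estimate is enough, provided its exponent is absolute.

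\begin{prop}\label{stab}
There is an absolute constant $C_1\ge1$ with the following property. If $\|g\|\le D^{-1}2^{-C_1m}$, then for $P=P_m+Q$ the problem on $\Gamma_{m+1}$ has a solution, holomorphic and $2\pi$-periodic in $\lambda\in\Sigma_{m+1}$, and holomorphic in $t$ near $R'=R_m(\lambda)\cap V_{m+1}$. The quantities $s,\nu,J$, and the functions $z,z',\phi,\phi'$ on $R'$, are within $D2^{C_1m}\|g\|$ of those at stage $m$. Moreover
\begin{equation}\label{quad}
\Bigl|2L(s-s_m)+\int_{\Gamma_{m+1}}\phi_mk\,dt\Bigr|\le D2^{C_1m}\|g\|^2.
\end{equation}
\end{prop}
\pf Consider the Cauchy problem with data $X$ and with $P=P_m+\theta Q$, $\theta\in\mathbb C$. Let $X_m$ be the data at stage $m$, and put $\alpha=|X-X_m|+|\theta|\sup_{R'}|Q|$. We reach every point of $R'$ from $-L$ along $\Gamma_{\rm out}\cup\Gamma_{\rm in}$ and then a vertical segment. These paths have length at most $D$, and by \eqref{cone}
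$$\int\frac{|dt|}\rho\le D+C\log\frac1{\delta_m}\le D+Cm$$
along them.

Let $v=z-z_m$. As long as $|v|,\alpha\le1$, Lemma \ref{apriori} gives
$$|v''|\le|v'|+(D+C\rho^{-2})(|v|+\alpha).$$
Hence $Y=\alpha+|v|+\rho|v'|$ satisfies $|Y'|\le(D+C/\rho)Y$ along the paths. By Gronwall's inequality, $z$ exists on $R'$ if $\alpha\le D^{-1}2^{-Cm}$, and $|v|+|v'|\le D2^{Cm}\alpha$. The function $\phi-\phi_m$ solves a linear equation whose coefficients obey the same bounds, with right side $(W-W_m)\phi_m+\nu-\nu_m$. So it satisfies an estimate of the same form.

Thus $\Psi$ is holomorphic in $(X,\theta)$, and bounded by $D2^{Cm}$, for $\alpha\le D^{-1}2^{-Cm}$. By Section \ref{base} and (H3), $|J_m^{-1}|\le D$ when $\eta$ is small. We apply Cauchy's estimates, \eqref{Qb}, and the contraction principle for $X\mapsto X-J_m^{-1}\Psi$. After increasing $C$ and $D$, for $|\theta|\,\|g\|\le D^{-1}2^{-Cm}$ we obtain a zero $X(\theta)$ with $|X(\theta)-X_m|\le1$. It is holomorphic in $\theta$, and unique in a ball about $X_m$ whose radius does not depend on $\lambda$.

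The map $\Psi$ can be computed on $\Gamma_{m+1}$, which does not depend on $\lambda$. So this zero is holomorphic and periodic in $\lambda$. Cauchy's estimates in $\theta$ give the stated bounds at $\theta=1$. They also bound the second order Taylor remainder of $s$, which by Lemma \ref{var} gives \eqref{quad}. \epf

\section{Proof of the main theorems}\label{proofs}

\noindent{\bf The induction.} Put $\ell=C_1+3$. Fix $\delta_0$ so small that the preceding arguments apply and the term $C\kappa$ in \eqref{contr} below is at most $2^{-\ell-1}$. Then fix $n$, and take $\eta$ small.

Assume (H1)--(H5) up to stage $m$, and let $P_{m+1}=P_m+Q$. By (H5),
$$D2^{C_1m}\|g\|\le D\eta^22^{-3m}\le\eta\delta_m^3.$$
So Proposition \ref{stab} applies and gives the solution at stage $m+1$. Lemma \ref{refine} defines $\tau_{m+1}$ and $A_{m+1}$. They are holomorphic in $\mu$, because the Cauchy data and the point $t_1$ are. The lemma also extends the solution to $R_{m+1}(\lambda)$. With \eqref{Qb} and Lemma \ref{gap}, this proves (H1)--(H4) at stage $m+1$.

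The function $2Ls_m-g-k_2$ has no positive frequencies. Hence Proposition \ref{main} and \eqref{quad} give
\begin{equation}\label{contr}
\|2Ls_{m+1}^+\|_{\sigma_{m+1}}\le(C\kappa+D\eta)\|g\|\le2^{-\ell}\|g\|,
\end{equation}
which is (H5). None of the smallness conditions depends on $m$. So all stages exist, whenever $\ep>0$, $|c|$ and $1-r$ are small enough.

\medskip
\noindent{\bf Return to the real line.} Let $\zeta=\ep e^{i\xi}$ with $\xi\in\R$. By Section \ref{base} and (H3),
$$|z_m(-L)|+|z_m'(-L)|+|s_m|\le D(\eta+\ep).$$
On $V_m$ we have $|e^{\pm iP_m}|\le D$. So $|z''+cz'|\le D\ep+|s_m|$ as long as $|z|\le1$. For small $\eta$ and $\ep$, the function $z_m$ therefore continues to all of $V_m$, with $|z_m|\le1$. By Cauchy's theorem it is a periodic solution of \eqref{z} with mean zero on the real interval $[-L,L]$.

Such a pair $(z,s)$, with $|z|\le1$, is unique. Indeed, the difference $v$ of two of them satisfies $v''+cv'={\rm const}+O(\ep|v|)$. Multiplying by $\bar v$, integrating and taking real parts gives $\int|v'|^2\le C\ep\int|v|^2$. So $v=0$ for small $\ep$, by Wirtinger's inequality.

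Since $\bar\zeta=\ep^2/\zeta$ and $P_m$ is real, $(-\bar z_m,\bar s_m)$ is also such a pair. Thus $z_m$ is purely imaginary and $s_m$ is real. It follows that $s_m-2\re s_m^+$ is constant on the line $\im\lambda=\log\ep$. By (H5), $s_m^+\to0$ uniformly on this line. By (H3), $s_m$ converges there. Its limit is therefore a real constant $s^*$.

By (H1), $P_m-P_0$ converges uniformly in $|\im t|\le2$. So $P=\lim P_m$ is real-analytic and $2L$-periodic. By (H3) the Cauchy data converge uniformly in $\xi$, and hence $z_m$ converges on $[-L,L]$ to a solution $z(\cdot,\xi)$, continuous and $2\pi$-periodic in $\xi$. The real functions $u_\xi=\xi+P-iz(\cdot,\xi)$ are $2L$-periodic, satisfy $u_{\xi+2\pi}=u_\xi+2\pi$, and solve
\begin{equation}\label{small}
u''+cu'+4\ep\sin u=P''+cP'+s^*.
\end{equation}
After a translation of the parameter, $u_\xi$ has mean $\xi$.

\medskip
\noindent{\bf Proof of Theorems \ref{teo1} and \ref{teo2}.} Let $a,c,T$ be given. Put $\vartheta=2Lj/T$, where $j$ is a positive integer. For large $j$ the construction applies with $\ep=a/(4\vartheta^2)$ and with $c/\vartheta$ in place of $c$. By \eqref{small}, the functions $u_\xi(\vartheta t)$ are $T$-periodic solutions of \eqref{pend}, with the constant $\vartheta^2s^*$ and with
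$$h(t)=\vartheta^2P''(\vartheta t)+c\,\vartheta P'(\vartheta t).$$
This $h$ is real-analytic and has mean zero. Both theorems now follow from Lemma \ref{touch}. \epf

\section{Discussion and examples}\label{disc}

In the variable $v=u-P$, problem \eqref{pend} reads
\begin{equation}\label{v}
v''+cv'+a\sin(v+P(t))=s.
\end{equation}
This is a periodic problem as soon as $e^{iP}$ is periodic. It comes from \eqref{pend} only when $P$ itself is periodic.

\medskip
\noindent{\bf Example 1.} Let $c=0$, $T=2\pi$ and $P(t)=t$. The free pendulum has a rotation $U$ with $U(t+2\pi)=U(t)+2\pi$. The functions $U(t+\xi)-t$ form a curve of periodic solutions of \eqref{v} with $s=0$. This is a well-known degenerate equation of pendulum type, in which $e^{iP}$ has winding number one. In our construction the winding is removed near $t=\pm L$. The inequality $P_*'(\pm L)^2>e^4$ keeps the poles away from these points for all the values of $\zeta$ that we use. This is why we needed a phase with two different speeds.

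\medskip
\noindent{\bf Example 2.} Suppose $P$ is periodic and $\max P-\min P<\pi$. Then there is a constant $v_1$ with $\sin(v_1+P)>0$ everywhere. For small $|s|$, the constants $v_1$ and $v_1+\pi$ are ordered sub- and super-solutions of \eqref{v}, so $s_-^*(h)<0<s_+^*(h)$. This classical observation shows that a degenerate forcing cannot be a small perturbation of $h=0$. In our construction the oscillation of $P$ is close to $4\pi n$.

\medskip
When $aT^2$ or $|c|T$ is not small, our forcing has a period $T/j$ with $j$ large. We do not know whether it can always be chosen with minimal period $T$. Nor do we know whether a trigonometric polynomial can be degenerate.

\begin{thebibliography}{99}
\bibitem{Ca} A. Castro, Periodic solutions of the forced pendulum equation, in {\it Differential Equations}, Academic Press, 1980, 149--160.
\bibitem{Da} E.N. Dancer, On the use of asymptotics in nonlinear boundary value problems, Ann. Mat. Pura Appl. 131 (1982), 167--185.
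\bibitem{FQS} P. Felmer, A. Quaas, B. Sirakov, Landesman-Lazer type results for second order Hamilton-Jacobi-Bellman equations, arXiv:1010.5453.
\bibitem{FM} G. Fournier, J. Mawhin, On periodic solutions of forced pendulum-like equations, J. Differential Equations 60 (1985), 381--395.
\bibitem{Ga} M.G. Gasymov, Spectral analysis of a class of second-order non-self-adjoint differential operators, Funct. Anal. Appl. 14 (1980), 11--15.
\bibitem{Ge} V.G. Gelfreich, Reference systems for splittings of separatrices, Nonlinearity 10 (1997), 175--193.
\bibitem{Ha} G. Hamel, \"Uber erzwungene Schwingungen bei endlichen Amplituden, Math. Ann. 86 (1922), 1--13.
\bibitem{KZ} V. Kaloshin, K. Zhang, Density of convex billiards with rational caustics, Nonlinearity 31 (2018), 5214--5234.
\bibitem{KO} R. Kannan, R. Ortega, An asymptotic result in forced oscillations of pendulum-type equations, Appl. Anal. 22 (1986), 45--53.
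\bibitem{LL} E.M. Landesman, A.C. Lazer, Nonlinear perturbations of linear elliptic boundary value problems at resonance, J. Math. Mech. 19 (1970), 609--623.
\bibitem{MMOW} P. Mart\'{\i}nez-Amores, J. Mawhin, R. Ortega, M. Willem, Generic results for the existence of nondegenerate periodic solutions of some differential systems with periodic nonlinearities, J. Differential Equations 91 (1991), 138--148.
\bibitem{M} J. Mawhin, Global results for the forced pendulum equation, in {\it Handbook of Differential Equations: Ordinary Differential Equations}, Vol. 1, Elsevier, 2004, 533--589.
\bibitem{MW} J. Mawhin, M. Willem, Multiple solutions of the periodic boundary value problem for some forced pendulum-type equations, J. Differential Equations 52 (1984), 264--287.
\bibitem{Mo} J. Moser, A rapidly convergent iteration method and non-linear differential equations II, Ann. Scuola Norm. Sup. Pisa 20 (1966), 499--535.
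\bibitem{O} R. Ortega, Prevalence of non-degenerate periodic solutions in the forced pendulum equation, Adv. Nonlinear Stud. 13 (2013), 219--229.
\bibitem{OT} R. Ortega, M. Tarallo, Degenerate equations of pendulum-type, Commun. Contemp. Math. 2 (2000), 127--149.
\end{thebibliography}
\end{document}
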